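\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qp}{\Q_p}
\newcommand{\Zp}{\Z_p}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title{Anticyclotomic heights and the shadow lines of Mazur and Rubin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
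For an elliptic curve over $\Q$ of rank two and an odd prime $p$ of good
ordinary reduction, we show that at most eight imaginary quadratic fields
in which $p$ splits can have the same shadow line. This proves the
conjecture of Balakrishnan, \c{C}iperiani, Mazur and Rubin that there are
infinitely many shadow lines. It also answers, up to this bounded
ambiguity, the question of Mazur and Rubin whether the line determines the
field. The proof treats the heights of different fields simultaneously, by
a transcendence argument for the $p$-adic sigma function.

As a second application, we show that for a curve of rank one the
anticyclotomic height pairing has the rank predicted by Bertolini and
Darmon for all but at most three such fields.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let $E$ be an elliptic curve over $\Q$, let $p$ be an odd prime of good
ordinary reduction, and let $K$ be an imaginary quadratic field in which
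$p$ splits. This paper studies how the anticyclotomic $p$-adic height
pairing on $E(K)$ varies with $K$.

Suppose that $E$ has algebraic and analytic rank two, that the primes
dividing its conductor split in $K$, and that the twist of $E$ by $K$ has
analytic rank one. If the relevant Tate-Shafarevich groups are finite, the
universal norms from the anticyclotomic $\Zp$-extension of $K$ span a line
in $E(K)\otimes\Qp$, the \emph{shadow line} of $K$. Mazur and
Rubin~\cite{MR} conjectured that it lies in the plane $E(\Q)\otimes\Qp$.
They asked which lines arise in this way, and whether the shadow line
determines $K$ (see~\cite[Section~1]{BCMR}).

Universal norms lie in the kernel of the height pairing, so the shadow
line is equal to this kernel as soon as the pairing is non-zero.
Balakrishnan, \c{C}iperiani, Lang, Mirza and Newton~\cite{BCLMN} turned
this into an algorithm. Balakrishnan, \c{C}iperiani, Mazur and
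Rubin~\cite{BCMR} then computed thousands of shadow lines. They conjectured
that a given pair $(E,p)$ has infinitely many of them and, more precisely,
that they are equidistributed when $p$ is not anomalous. As far as we
know, infinitude had not been proved for a single pair. On the side of
transcendence theory, the closest result is Bertrand's~\cite{Ber82}
non-vanishing theorem for the $p$-adic height of a point on a curve with
complex multiplication.

We prove that the pairing is non-zero for all but at most two of these
fields, and that \emph{no line is the shadow line of more than eight of
them}. In particular there are infinitely many shadow lines
(Theorem~\ref{shadow} and Corollary~\ref{norms}). The statements about
kernels of height pairings are unconditional. Finiteness of
Tate-Shafarevich groups enters only, as in~\cite{BCMR}, to guarantee that
non-zero universal norms exist. For a curve of any rank $r$ the number
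eight is replaced by $r(r+2)$. We do not prove that eight can be replaced
by one, and we do not prove equidistribution.

The proof starts from the decomposition of the height into local terms.
The term above $p$ is the logarithm of the $p$-adic sigma function, and so
does not depend on $K$. The other terms involve the class group of $K$ and
are hard to control, but they add up to the logarithm of an algebraic
number. We may therefore put heights belonging to \emph{different} fields
into one matrix. This matrix is not the matrix of a height pairing over
any one of them, but its rank can be bounded from below as in the six
exponentials theorem. Nine equal shadow lines would make the rank too
small.

The idea of studying orthogonality for heights through extensions of $E$
by tori is due to Bertrand~\cite{Ber82,Ber94}. Our rank bound is a variant
of Waldschmidt's theorem on analytic subgroups~\cite{Wal}. We prove it
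directly, with an interpolation determinant in the sense of
Laurent~\cite{Lau}. This lets us use a much larger degree along the torus
than along $E$, which improves the numerical bounds.

We finish with an application to the conjecture of Bertolini and Darmon on
the rank of the anticyclotomic pairing, with a uniqueness statement for
curves of large rank, and with an example showing that exceptional fields
can occur.

\section{The anticyclotomic height and the sigma function}
\label{sec:height}

In this section we recall the formula for $p$-adic heights in terms of the
sigma function, and we isolate the part of it which is independent of the
field.

Fix a minimal Weierstrass equation
\begin{equation}\label{weier}
  y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6
\end{equation}
for $E$, with invariant differential $\omega$ and parameter $t=-x/y$. The
function $t$ identifies the kernel of reduction $E_1\subset E(\Qp)$ with
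$p\Zp$. Let $\sigma\in t+t^2\Zp[[t]]$ be the sigma function of Mazur and
Tate~\cite{MT91}. We view it as an odd function on $E_1$, which vanishes
only at $0$. When $P$, $R$ and $P+R$ are non-zero points of $E_1$ we put
\begin{equation*}
  \theta(P,R)=\frac{\sigma(P+R)}{\sigma(P)\sigma(R)}\;.
\end{equation*}
We use the branch of the logarithm with $\log_p(p)=0$.

\begin{definition}
  An imaginary quadratic field $K$ is \emph{admissible} if $p$ splits in
  $K$. We regard each admissible field as a subfield of $\Qp$, and write
  $\mathfrak{p}$ for the corresponding prime. We write $c$ for complex
  conjugation and $E(K)^-$ for the group of $R\in E(K)$ with $cR=-R$.
\end{definition}

Let $K$ be admissible. To a continuous idele class character
$\chi:\mathbb{A}_K^\ast/K^\ast\to\Qp$, Mazur and Tate~\cite{MT83} attach a
symmetric bilinear pairing $\pair{\cdot}{\cdot}_\chi$ on $E(K)$, which we
extend to $E(K)\otimes\Qp$. It is linear in $\chi$ and satisfies
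$\pair{S}{T}_{\chi\circ c}=\pair{cS}{cT}_\chi$.

Let $E(K)^\circ$ consist of the points which reduce to $0$ at both primes
above $p$, and to a non-singular point of~\eqref{weier} at every prime. It
is a subgroup of finite index. For $S\ne0$ in $E(K)^\circ$, let
$\mathfrak{d}(S)$ be the ideal whose square is the denominator of $x(S)$.
Let $s(S)$ be an idele with associated ideal $\mathfrak{d}(S)$ whose
component at each $v|p$ is $\sigma(S)$, computed in $K_v$. Up to a
non-zero normalizing constant, which we take to be $1$, one
has~\cite[Section~2]{MST}
\begin{equation}\label{mst}
  \tfrac12\pair{S}{S}_\chi=\chi(s(S))\;.
\end{equation}
The local terms on the right are proportional to the Coleman-Gross local
heights of $(S)-(0)$ with itself, taken with respect to the tangent
vectors dual to $\omega$. Above $p$ this is a result of Balakrishnan and
Besser~\cite[Section~4]{BB}.

For a fractional ideal $\mathfrak{a}$ of $K$ with
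$\mathfrak{a}^h=(\alpha)$, $h\ge1$, put
$\Log\mathfrak{a}=h^{-1}\log_p\alpha$. This is well-defined because the
units of $K$ are roots of unity. Writing $(\xi)$ for the ideal of an idele
$\xi$, the formula
\begin{equation*}
  \chi_K(\xi)=\log_p(\xi_{\mathfrak{p}})-\Log\,(\xi)
\end{equation*}
defines an idele class character which is ramified exactly at
$\mathfrak{p}$. The character $(\chi_K-\chi_K\circ c)/2$ is non-zero and
anti-invariant, so it cuts out the anticyclotomic $\Zp$-extension. Its
pairing is the \emph{anticyclotomic height pairing}, which we denote by
$\pair{\cdot}{\cdot}_K$. Thus
\begin{equation}\label{anti}
  \pair{S}{T}_K=\tfrac12\bigl(\pair{S}{T}_{\chi_K}
  -\pair{cS}{cT}_{\chi_K}\bigr)\;.
\end{equation}
In particular, $E(\Q)$ and $E(K)^-$ are both isotropic.

\begin{proposition}\label{algebraic}
  Let $P\in E(\Q)$ and $R\in E(K)^-$ be non-torsion points of
  $E(K)^\circ$, and suppose that $m=\pair{P}{R}_K$ lies in $p\Zp$. Then
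  $\theta(P,R)\exp(-m)$ is an algebraic number.
\end{proposition}
\begin{proof}
By~\eqref{anti} we have $m=\pair{P}{R}_{\chi_K}$. Applying~\eqref{mst} to
$P+R$, $P$ and $R$ gives
\begin{equation*}
  m=\log_p\theta(P,R)-
  \Log\bigl(\mathfrak{d}(P+R)\,\mathfrak{d}(P)^{-1}\mathfrak{d}(R)^{-1}\bigr)\;.
\end{equation*}
So $\beta=\theta(P,R)\exp(-m)$ satisfies $\log_p(\beta^h/\alpha)=0$ for
some $h\ge1$ and $\alpha\in K^\ast$. The kernel of $\log_p$ on $\Qp^\ast$
is generated by $p$ and roots of unity, hence $\beta$ is algebraic.
\end{proof}

\section{Algebraic values of sigma quotients}
\label{sec:nets}

In this section we separate the values of $\sigma$ on a group of algebraic
points into an algebraic factor of controlled size and the exponential of
a quadratic form. The algebraic factors make up an elliptic net in the
sense of Stange~\cite{Sta}.

Let $\Lambda\subset\C$ be the period lattice of $\omega$, and let
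$\sigma_\infty$ be its Weierstrass sigma function. It has rational Taylor
coefficients, and for $\lambda\in\Lambda$ we have
\begin{equation}\label{quasi}
  \sigma_\infty(z+\lambda)=
  \epsilon(\lambda)e^{\eta(\lambda)(z+\lambda/2)}\sigma_\infty(z),
\end{equation}
where $\eta$ is additive, $\epsilon(\lambda)=\pm1$ and
$\epsilon(n\lambda)=\epsilon(\lambda)^{n^2}$. If $z$ is the formal
logarithm of $E$, the differential equation for
$\sigma$~\cite[Theorem~1.3]{MST} shows that, as power series,
\begin{equation}\label{gauss}
  \sigma=\sigma_\infty(z)\exp(\kappa z^2)\quad\text{for some }\kappa\in\Qp\;.
\end{equation}
In particular $\sigma$ satisfies the classical identities
\begin{equation}\label{addition}
  \frac{\sigma(S+T)\sigma(S-T)}{\sigma(S)^2\sigma(T)^2}=x(T)-x(S),\qquad
  \frac{\sigma(2S)}{\sigma(S)^4}=\pm\psi(S),
\end{equation}
where $\psi=2y+a_1x+a_3$.

Let $M\subset\Qp$ be a number field, and let $S_1,\dots,S_n\in E(M)\cap E_1$
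be linearly independent over $\Z$. For $v\in\Z^n$ write
$v\cdot S=\sum v_iS_i$ and set
\begin{equation*}
  q(v)=\prod_i\sigma(S_i)^{v_i^2}\prod_{i<j}\theta(S_i,S_j)^{v_iv_j},
  \qquad W(v)=\frac{\sigma(v\cdot S)}{q(v)}\;.
\end{equation*}
Given $z_1,\dots,z_n\in\C$, define $\theta_\infty$ and $q_\infty$ by the
same formulas, with $\sigma_\infty$ and the $z_i$ in place of $\sigma$ and
the $S_i$.

\begin{lemma}\label{net}
  We have $W(v)\in M$. If $M$ is embedded in $\C$ and $z_i$ is an elliptic
  logarithm of $S_i$, then $W(v)=\sigma_\infty(v\cdot z)/q_\infty(v)$.
\end{lemma}
\begin{proof}
We may assume $v\ne0$. Regard
$\Omega=\sigma_\infty(v\cdot z)/q_\infty(v)$ as a function of $z\in\C^n$.
It is a product $\prod_\ell\sigma_\infty(\ell(z))^{e_\ell}$ over integral
linear forms $\ell$, and the definition of $q_\infty$ gives
$\sum e_\ell\ell^2=0$. By~\eqref{quasi} it is therefore periodic under
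$\Lambda^n$, so it is a rational function on $E^n$. It is defined over
$\Q$, being a quotient of power series with rational coefficients. Its
divisor is supported where one of $v\cdot z$, $z_i$, $z_i+z_j$ lies in
$\Lambda$, so it is regular at $S=(S_1,\dots,S_n)$.

It remains to see that $W(v)=\Omega(S)$. Write $\Omega=f/g$, where $f$ and
$g$ are polynomials over $\Q$ in the Weierstrass coordinates and
$g(S)\ne0$. The exponential factors in~\eqref{gauss} cancel because
$\sum e_\ell\ell^2=0$, so $f/g=\prod\sigma(\ell)^{e_\ell}$ formally. After
clearing denominators, this is an identity between power series in
$t_1,\dots,t_n$ with bounded coefficients, which we may evaluate at $S$.
\end{proof}

\begin{lemma}\label{size}
  For each place $w$ of $M$ there is a constant $c_w\ge0$, equal to $0$
  for almost all $w$, such that $|W(v)|_w\le\exp(c_w\|v\|^2)$ for all
  $v\in\Z^n$.
\end{lemma}
\begin{proof}
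Let $\lambda_w$ be the N\'eron local height of~\cite[Chapter~VI]{Sil} plus
$\frac1{12}\log|\Delta_E|_w$, where $\Delta_E$ is the discriminant
of~\eqref{weier}. It is bounded below, and at finite places of good
reduction it equals $\frac12\log\max(1,|x|_w)$. With this normalization,
\begin{align*}
  \lambda_w(S+T)+\lambda_w(S-T)-2\lambda_w(S)-2\lambda_w(T)
  &=-\log|x(T)-x(S)|_w,\\
  \lambda_w(2S)-4\lambda_w(S)&=-\log|\psi(S)|_w
\end{align*}
whenever the arguments are non-zero. Since $q$ is quadratic, the
identities~\eqref{addition} remain true with $W(v)$ in place of
$\sigma(v\cdot S)$. It follows that the even function
\begin{equation*}
  f_w(v)=\log|W(v)|_w+\lambda_w(v\cdot S)\quad(v\ne0),\qquad f_w(0)=0,
\end{equation*}
satisfies the parallelogram law, and so is a real quadratic form. On the
standard basis vectors $e_i$ and their sums $e_i+e_j$, $i<j$, we have
$W=1$. Hence $f_w=0$ for almost all $w$. The lemma follows from
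$\log|W(v)|_w\le f_w(v)-\inf\lambda_w$ and $W(0)=0$.
\end{proof}

\section{A zero estimate on an extension of $E$ by a torus}
\label{sec:zero}

In this section we work over $\C$, and we prove the zero estimate which
will give us a non-zero determinant. The argument follows the method of
Masser and W\"ustholz~\cite{MW}.

Let $z_1,\dots,z_r\in\C$ have $\Z$-linearly independent images in
$E(\C)=\C/\Lambda$. The group
\begin{equation*}
  G=\bigl(\C\times(\C^\ast)^r\bigr)\big/
  \bigl\{(\lambda,e^{-\eta(\lambda)z_1},\dots,e^{-\eta(\lambda)z_r}):
  \lambda\in\Lambda\bigr\}
\end{equation*}
is an algebraic extension of $E$ by the torus $\mathbb{T}=\Gm^r$. We use
coordinates $(w,y_1,\dots,y_r)$. For $a\in\Z^r$, the push-out of $G$ by
the character $y^a$ has class $\pm a\cdot z$ in
$\operatorname{Ext}(E,\Gm)\cong E(\C)$, see~\cite{Ser}. Put
\begin{equation*}
  \Phi_a(w,y)=y^a\sigma_\infty(w+a\cdot z)\;.
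\end{equation*}
By~\eqref{quasi}, $\Phi_a/\sigma_\infty(w)$ descends to $G$. So does the
zero set of any homogeneous polynomial in the $\Phi_a$.

\begin{proposition}\label{zero}
  Let $d,A,B$ be positive integers. Let $F$ be a non-zero function which
  is a linear combination of products $\Phi_{a_1}\cdots\Phi_{a_d}$ with
  $a_1+\dots+a_d\in[0,A]^r$. Let $g_1,\dots,g_k\in G$ have $\Z$-linearly
  independent images in $E$. If $F$ vanishes at $b\cdot g=\sum b_jg_j$ for
  every integer vector $b\in[0,(r+1)B]^k$, then
  \begin{equation*}
    (B+1)^k\le(r+1)!\,d\,A^r\;.
  \end{equation*}
\end{proposition}
\begin{proof}
Compactify $G$ to $\bar G$ by letting each $y_i$ range over
$\mathbb{P}^1$. This is a fiber product of $\mathbb{P}^1$-bundles over
$E$, on which $G$ acts. Let $\xi$ be the class of a fiber and $\xi_i$ the
class of $\{y_i=\infty\}$. The divisor of $\Phi_{e_i}/\sigma_\infty(w)$
shows that the disjoint divisors $\{y_i=0\}$ and $\{y_i=\infty\}$ are
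numerically equivalent. So $\xi_i$ is nef, and numerically
\begin{equation*}
  \xi^2=\xi_i^2=0,\qquad \xi\,\xi_1\cdots\xi_r=1\;.
\end{equation*}
As $\sum\xi_i$ is nef and relatively ample, the class
$\mu=d\xi+A\sum\xi_i$ is ample, and $\mu^{r+1}=(r+1)!\,dA^r$. Looking at
the poles of $F/\sigma_\infty(w)^d$, we see that the zero set of $F$ is
$Z\cap G$ for an effective divisor $Z$ of class $\mu$. Since $G$ is
connected, all translates of $Z$ have class $\mu$.

We claim that a finite intersection of translates of $Z$ has at most
$\mu^{r+1}$ irreducible components. Indeed, attach to a closed subset the
sum of the positive integers $\mu^{\dim X}\cdot X$ over its components
$X$. For $\bar G$ the sum is $\mu^{r+1}$. Intersecting with a divisor of
class $\mu$ either keeps a component, or replaces it by subvarieties whose
degrees add up to at most its own. So the sum never increases, which
proves the claim.

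Now let $\Sigma_j=\{b\cdot g: b\in[0,jB]^k\cap\Z^k\}$ and
\begin{equation*}
  Y_j=G\cap\bigcap_{g'\in\Sigma_j}(Z-g'),\qquad 0\le j\le r+1\;.
\end{equation*}
These $r+2$ sets decrease, contain $0$, and have dimension at most $r$.
Hence $\dim Y_j=\dim Y_{j+1}$ for some $j\le r$. Let $V$ be a component of
$Y_{j+1}$ of this dimension. For each $g'\in\Sigma_1$ the translate $V+g'$
is contained in $Y_j$, and is therefore a component of $Y_j$.

Suppose that $(B+1)^k>\mu^{r+1}$. Then two of these translates coincide,
so the stabilizer $H$ of $V$ contains $b\cdot g$ for some non-zero
$b\in\Z^k$. The image of $b\cdot g$ in $E$ has infinite order, so the
algebraic group $H$ maps onto $E$. Since $\dim V\le r$ we have $H\ne G$.
Thus $H\cap\mathbb{T}\ne\mathbb{T}$, and some character $y^a$ with
$a\ne0$ is trivial on $H\cap\mathbb{T}$. The image of $H$ then splits the
push-out of $G$ by $y^a$. This gives $a\cdot z\in\Lambda$, a
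contradiction.
\end{proof}

\section{The rank of a matrix of heights}
\label{sec:rank}

In this section we prove a six exponentials theorem for the sigma
function, and we apply it to heights taken over several fields at once.

\begin{theorem}\label{sixexp}
  Let $k\ge r\ge1$, and let $P_1,\dots,P_r,R_1,\dots,R_k$ be $\Z$-linearly
  independent points of $E_1$ with algebraic coordinates. Let $m=(m_{ij})$
  be an $r\times k$ matrix of rank $\rho$ with entries in $p^2\Zp$, such
  that all the numbers
  \begin{equation*}
    \beta_{ij}=\theta(P_i,R_j)\exp(-m_{ij})
  \end{equation*}
  are algebraic. Then $(\rho+1)(r+k+2)\ge k(r+1)$.
\end{theorem}
\begin{proof}
Let $M\subset\Qp$ be a number field containing the $\beta_{ij}$ and the
coordinates of the points. We use the notation of Section~\ref{sec:nets}
for these $r+k$ points, writing $v=(a,b)\in\Z^r\times\Z^k$. Put
\begin{equation*}
  u(a,b)=W(a,b)\prod_{i,j}\beta_{ij}^{a_ib_j}\in M\;.
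\end{equation*}
After enlarging finitely many of the $c_w$, Lemma~\ref{size} gives
\begin{equation}\label{usize}
  |u(a,b)|_w\le\exp\bigl(c_w(\|a\|^2+\|b\|^2)\bigr)\;.
\end{equation}
Since $q(a,b)=q(a,0)q(0,b)\prod\theta(P_i,R_j)^{a_ib_j}$, we have in $\Qp$
\begin{equation}\label{upadic}
  u(a,b)=\frac{\sigma(a\cdot P+b\cdot R)\exp(-a^{\mathsf T}mb)}
  {q(a,0)\,q(0,b)}\;.
\end{equation}
Now embed $M$ in $\C$, and choose elliptic logarithms $z_i$ of $P_i$ and
$z'_j$ of $R_j$. Let $g_j$ be the element of $\C\times(\C^\ast)^r$ with
first coordinate $z_j'$ and with
$y_i=\beta_{ij}/\theta_\infty(z_i,z'_j)$. By Lemma~\ref{net} we have in
$\C$
\begin{equation}\label{ucomplex}
  u(a,b)=\frac{\Phi_a(b\cdot g)}{q_\infty(a,0)\,q_\infty(0,b)}\;.
\end{equation}

We next construct a non-zero determinant. Let $n$ be a large integer and
set
\begin{equation*}
  N=n^{r+1},\qquad D=n^{k-r},\qquad B=3(r+1)!\,N,
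\end{equation*}
so that $D^{r+1}N^r=N^k$. Implied constants will be independent of $n$.
Write each integer vector $a\in[0,DN]^r$, in one fixed way, as a sum of
$D$ integer vectors in $[0,N]^r$. For $0\le l\le D$, append to these $l$
copies of $e_1$, $l$ copies of $-e_1$ and $2(D-l)$ copies of $0$. This
attaches to the pair $(a,l)$ a list $a^{(1)},\dots,a^{(3D)}$ of vectors in
$[-N,N]^r$ with sum $a$. The number of pairs is
\begin{equation*}
  L=(D+1)(DN+1)^r,\qquad\text{and}\qquad N^k\le L\le2^{r+1}N^k\;.
\end{equation*}
Consider the matrix with columns indexed by these pairs, rows indexed by
the integer vectors $b\in[0,(r+1)B]^k$, and entries
\begin{equation*}
  \prod_{\nu=1}^{3D}u(a^{(\nu)},b)\;.
\end{equation*}

The $L$ functions $\prod_\nu\Phi_{a^{(\nu)}}$ are linearly independent.
Indeed, different $a$ give different monomials $y^a$, while for fixed $a$
we get a fixed non-zero function times the powers of the non-constant
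function $\Phi_{e_1}\Phi_{-e_1}/\Phi_0^2$. By~\eqref{ucomplex}, a linear
relation between the columns would therefore give a non-zero $F$ as in
Proposition~\ref{zero}, with $d=3D$ and $A=DN$. This is impossible, since
\begin{equation*}
  (B+1)^k>3(r+1)!\,N^k=(r+1)!\cdot3D\cdot(DN)^r\;.
\end{equation*}
Hence the matrix has a non-zero $L\times L$ minor $\Delta\in M$.

By~\eqref{usize}, $\log|\Delta|_w$ is at most $O(c_wLDN^2)$ at a finite
place, and at most $O(LDN^2)+\log L!$ at an infinite place. As
$\log L=O(\log N)$, the product formula bounds the valuation of $\Delta$
in $\Qp$ from above:
\begin{equation}\label{upper}
  \ord_p\Delta\le O(LDN^2)\;.
\end{equation}

For the lower bound, write $m=p^2XY$, where $X$ and $Y$ are matrices over
$\Zp$ of sizes $r\times\rho$ and $\rho\times k$. Let
$s=(s_1,\dots,s_\rho)$ be a column of variables, and let $\oplus$ be the
formal group law of $E$. The series
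\begin{equation*}
  f_a(t,s)=\sigma\bigl(t(a\cdot P)\oplus t\bigr)\exp(-p\,a^{\mathsf T}Xs)
\end{equation*}
lies in $\Zp[[t,s]]$. The numerator in~\eqref{upadic} is its value at
\begin{equation*}
  \zeta_b=\bigl(t(b\cdot R),\,pYb\bigr)\in(p\Zp)^{\rho+1}\;.
\end{equation*}
Let $\Delta'$ be the determinant with entries
$\prod_\nu f_{a^{(\nu)}}(\zeta_b)$, taken on the same rows as $\Delta$.
Each of the factors $q(a^{(\nu)},0)$ and $q(0,b)$ depends only on the
column or only on the row, and has valuation $O(N^2)$. Therefore
\begin{equation}\label{compare}
  \ord_p\Delta'=\ord_p\Delta+O(LDN^2)\;.
\end{equation}

Expand each column of $\Delta'$ into monomials in the $\rho+1$ variables.
A term in which two columns use the same monomial vanishes. Any other term
has valuation at least the sum of the degrees of $L$ distinct monomials.
Put $T=\lfloor(L/2)^{1/(\rho+1)}\rfloor$. At most $T^{\rho+1}\le L/2$
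monomials have degree less than $T$, so $\ord_p\Delta'\ge LT/2$. Together
with~\eqref{upper} and~\eqref{compare}, this gives $T=O(DN^2)$, that is,
\begin{equation*}
  n^{k(r+1)/(\rho+1)}=O(n^{r+k+2})\;.
\end{equation*}
Letting $n$ tend to infinity proves the theorem.
\end{proof}

\begin{corollary}\label{mixed}
  Let $r,k\ge1$ and let $K_1,\dots,K_k$ be admissible fields, not
  necessarily distinct. Let $P_1,\dots,P_r\in E(\Q)$ be independent, and
  let $R_j\in E(K_j)^-$ be such that the points belonging to any one field
  are independent. Then
  \begin{equation*}
    \rk\bigl(\pair{P_i}{R_j}_{K_j}\bigr)\ge
    \frac{rk-\min(r,k)-2}{r+k+2}\;.
  \end{equation*}
\end{corollary}
\begin{proof}
The Galois group of $\Q$ acts on $E(\Q)$ and on the various $E(K)^-$
through distinct characters, so all $r+k$ points are independent.
Multiplying them by a positive integer does not change the rank. We may
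thus assume that $P_i,R_j\in E(K_j)^\circ$ and
$\pair{P_i}{R_j}_{K_j}\in p^2\Zp$ for all $i$ and $j$. By
Proposition~\ref{algebraic}, the hypothesis of Theorem~\ref{sixexp} holds.
If $k\ge r$, its conclusion is the stated inequality. If $k<r$, exchange
the two sets of points, using the symmetry of $\theta$.
\end{proof}

\section{Application to the questions of Mazur and Rubin on shadow lines}
\label{sec:shadow}

We first show, for a curve of any rank, that a non-zero vector can be
orthogonal to only a few points on imaginary quadratic twists.

\begin{theorem}\label{general}
  Let $\Gamma\subset E(\Q)$ be a subgroup of rank $r$, and let
  $Q\in\Gamma\otimes\Qp$ be non-zero. Then
  \begin{equation*}
    \sum_{K\text{ admissible}}
    \rk\{R\in E(K)^-:\pair{Q}{R}_K=0\}\le r(r+2)\;.
  \end{equation*}
\end{theorem}
\begin{proof}
Suppose that the sum is at least $k$, where $k\ge r$. Choose $k$ points
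$R_j$ orthogonal to $Q$ as in Corollary~\ref{mixed}, and choose
independent points $P_1,\dots,P_r\in\Gamma$. The coordinates of $Q$ give a
linear relation between the rows of the matrix of heights. Hence
\begin{equation*}
  (r-1)(r+k+2)\ge rk-r-2,
\end{equation*}
which says that $k\le r(r+2)$.
\end{proof}

For the rest of this section suppose that $E(\Q)$ has rank two. Let $\KK$
be the set of admissible fields for which $E(K)^-$ has rank one. Let
$\KK_0$ be the set of admissible fields in which all primes dividing the
conductor split, and for which the twist of $E$ has analytic rank one.
These are the fields considered in~\cite{BCMR}. By the theorems of
Gross-Zagier and Kolyvagin~\cite{GZ,Kol}, we have $\KK_0\subset\KK$. Write
$N_K\subset E(K)\otimes\Qp$ for the kernel of $\pair{\cdot}{\cdot}_K$.

\begin{theorem}\label{shadow}
  Let $E/\Q$ have rank two and good ordinary reduction at the odd prime
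  $p$.
  \begin{enumerate}
  \item\label{one} For all but at most two $K\in\KK$, the kernel $N_K$ is
    a line contained in $E(\Q)\otimes\Qp$.
  \item\label{two} A line in $E(\Q)\otimes\Qp$ is contained in $N_K$ for
    at most eight $K\in\KK$, and for at most three if it is spanned by a
    rational point.
  \item\label{three} If $E$ has root number $+1$, for instance if it has
    analytic rank two, then infinitely many distinct lines of
    $E(\Q)\otimes\Qp$ are of the form $N_K$ with $K\in\KK_0$.
  \end{enumerate}
\end{theorem}
\begin{proof}
For $K\in\KK$ choose a non-torsion point $R_K\in E(K)^-$. Recall that both
eigenspaces of $c$ are isotropic. So if the linear form
$\pair{\cdot}{R_K}_K$ on $E(\Q)\otimes\Qp$ is non-zero, then $N_K$ is its
kernel. If this form vanished for three fields, we would have a matrix of
rank $0$ in Corollary~\ref{mixed} with $r=2$ and $k=3$, where the lower
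bound is $2/7$. This proves~\eqref{one}. Part~\eqref{two} is
Theorem~\ref{general} with $r=2$ and with $r=1$.

Suppose that the root number is $+1$. Bump, Friedberg and
Hoffstein~\cite{BFH} show that for every finite set of primes, containing
those dividing the conductor, there is an imaginary quadratic field in
which they all split and for which the twisted $L$-function has a simple
zero at $1$. We include $p$ in this set, together with the primes which
ramify in any fields already found. This shows that $\KK_0$ is infinite,
and~\eqref{three} follows from \eqref{one}~and~\eqref{two}.
\end{proof}

We now pass to universal norms. Let $K_n$ be the layers of the
anticyclotomic $\Zp$-extension of $K\in\KK_0$, and put
\begin{equation*}
  U_K=\Bigl(\bigcap_n\operatorname{Norm}_{K_n/K}
  \bigl(E(K_n)\otimes\Zp\bigr)\Bigr)\otimes_{\Zp}\Qp
  \subset E(K)\otimes\Qp\;.
\end{equation*}
We need two facts, both recalled in~\cite[Section~1]{BCMR}. First,
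$U_K\subset N_K$, by~\cite[Proposition~4.5.2]{MT83}. Second, suppose as
in~\cite{BCMR} that $E$ has analytic rank two and no rational $p$-torsion,
and that the $p$-primary part of the Tate-Shafarevich group of $E/K_n$ is
finite for all $n$. Then, by the work of Cornut and Vatsal, $U_K$ is a
line~\cite[Corollary~4.4]{MR}. This is the shadow line of $K$.

\begin{corollary}\label{norms}
  Among the fields $K\in\KK_0$ with $U_K\ne0$, all but at most two satisfy
  $U_K=N_K\subset E(\Q)\otimes\Qp$, and at most eight have the same $U_K$.
  In particular, if the hypotheses just recalled hold for the fields in
  $\KK_0$, there are infinitely many distinct shadow lines in
  $E(\Q)\otimes\Qp$.
\end{corollary}
\begin{proof}
The first assertion follows from $U_K\subset N_K$ and part~\eqref{one} of
Theorem~\ref{shadow}. If two distinct fields have the same $U_K$, as a
subspace of $E(\bar\Q)\otimes\Qp$, then this subspace is fixed pointwise
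by the Galois group of $\Q$. It is therefore contained in
$E(\Q)\otimes\Qp$, and part~\eqref{two} applies. The last assertion
follows from part~\eqref{three}.
\end{proof}

\begin{remark}
The inclusion $U_K\subset E(\Q)\otimes\Qp$ is the sign conjecture
of~\cite{MR} in this situation. A complete answer to the uniqueness
question would require Corollary~\ref{mixed} to give rank two when
$r=k=2$. That is a statement of the type of the $p$-adic four exponentials
conjecture, and our method does not reach it.
\end{remark}

\section{Further applications and an example}
\label{sec:further}

We now allow $E(\Q)$ to have any rank $r^+$, and we write $r^-$ for the
rank of $E(K)^-$. Since the two eigenspaces are isotropic, the pairing
$\pair{\cdot}{\cdot}_K$ has rank at most $2\min(r^+,r^-)$. Equality is
part of the maximal non-degeneracy conjecture of Bertolini and
Darmon~\cite{BD}.

\begin{proposition}\label{bd}
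  Among the admissible fields with $\min(r^+,r^-)\le1$, there are at most
  three for which $\pair{\cdot}{\cdot}_K$ has rank less than
  $2\min(r^+,r^-)$. In particular, if $E(\Q)$ has rank one, the pairing
  has the predicted rank for all but at most three admissible fields.
\end{proposition}
\begin{proof}
For an exceptional field we have $\min(r^+,r^-)=1$, and the pairing
vanishes identically. Apply Theorem~\ref{general} to the group generated
by one non-torsion point of $E(\Q)$.
\end{proof}

Thus, if $E$ has rank one, the anticyclotomic regulator is non-zero for
all but at most three admissible fields whose twist has rank one. For
curves of large rank the ambiguity in recovering the field disappears.

\begin{proposition}
  Suppose that $r^+\ge9$. Let $K\ne K'$ be admissible, and let
  $R\in E(K)^-$ and $R'\in E(K')^-$ be non-torsion. Then the orthogonal
  complements of $R$ and of $R'$ in $E(\Q)\otimes\Qp$ are distinct
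  hyperplanes.
\end{proposition}
\begin{proof}
For $r=9$ and $k=2$ the lower bound in Corollary~\ref{mixed} is $14/13$.
So the linear forms $\pair{\cdot}{R}_K$ and $\pair{\cdot}{R'}_{K'}$ are
independent.
\end{proof}

\begin{example}[Complex multiplication]
In the generality in which we have stated it, Proposition~\ref{bd} must
allow an exception. Let $E/\Q$ have rank one and complex multiplication by
an order in $K$. Since $p$ is ordinary, $K$ is admissible. Let
$\iota\ne0$ be an endomorphism with $\bar\iota=-\iota$, and let
$P\in E(\Q)$ be non-torsion. Then $\iota P$ spans $E(K)^-\otimes\Q$. The
adjoint of $\iota$ for the height pairing is $\bar\iota$, so
\begin{equation*}
  \pair{P}{\iota P}_K=\pair{\bar\iota P}{P}_K=-\pair{P}{\iota P}_K\;.
\end{equation*}
Hence the anticyclotomic pairing on $E(K)$ vanishes. For such a curve the
field of complex multiplication is exceptional, and Proposition~\ref{bd}
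leaves room for at most two others.
\end{example}

\end{document}
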